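\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\refldim}{refldim}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{Egyptian fractions and the number of reflexive polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use sums of unit fractions to construct large families of lattice polytopes with symmetric $h^*$-vector. We show that the number of reflexive polytopes of dimension $d$ is triply exponential in $d^{1-o(1)}$, while the number of their $h^*$-polynomials is $2^{2^{d+O(\log d)}}$. We disprove, for all $d\ge 45$, Nill's conjecture that a reflexive polytope has at most $6^{d/2}$ vertices. In fact, almost all reflexive polytopes have doubly exponentially many vertices in $d^{1-o(1)}$. As an application, we determine the growth of the reflexive dimension of a lattice polytope under dilation, a problem of Haase and Melnikov.
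\end{abstract}

\maketitle

\section{Introduction}

Let $P$ be a lattice polytope of dimension $d$, and let $f_P(t)$ be the number of lattice points in $tP$. The \emph{$h^*$-polynomial} of $P$ is defined by
\[
\sum_{t\ge 0} f_P(t)z^t=\frac{h^*_0+h^*_1z+\cdots+h^*_dz^d}{(1-z)^{d+1}}.
\]
Describing the polynomials that arise in this way is a basic problem of Ehrhart theory. Stapledon \cite{StaAdditive} approached it through additive number theory, and paid particular attention to the symmetric case $h^*_i=h^*_{d-i}$. For $d\le 6$ he found all the balanced linear inequalities that hold in this case.

By a theorem of Hibi \cite{Hibi}, the symmetry holds exactly when $P$ is \emph{reflexive}. This means that there is a lattice point $o$ such that $P$ is cut out by inequalities $u\ge 0$, where each $u$ is an affine function, integer-valued on the lattice, with $u(o)=1$. Reflexive polytopes correspond to Gorenstein toric Fano varieties, and they underlie Batyrev's construction of mirror pairs of Calabi--Yau varieties \cite{Batyrev}. In each dimension there are finitely many up to lattice equivalence \cite{LZ}. The symmetric case of the problem therefore has a finite answer, and one may ask for its size.

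\begin{question}\label{q}
How many reflexive polytopes of dimension $d$ are there, how many $h^*$-polynomials do they have, and how complicated can they be?
\end{question}

Write $R(d)$ for the number of lattice equivalence classes of reflexive $d$-polytopes, and $H(d)$ for the number of their $h^*$-polynomials. We recall what is known. The values of $R(d)$ for $d\le 4$ are $1$, $16$, $4319$ and $473800776$, the last two being due to Kreuzer and Skarke \cite{KS3,KS4}. From these values Skarke extrapolated the estimate $R(d)\approx 2^{2^{d+1}-4}$ \cite{Skarke}. The lower bounds known to us come from simplices. Every way of writing $1$ as a sum of $d+1$ unit fractions gives a reflexive simplex \cite{Batyrev,NillSimplices}, and Konyagin \cite{Konyagin} showed that there are at least $2^{2^{cd/\log d}}$ such sums.

On the third part of the question, Nill conjectured in \cite{NillGorenstein} that a reflexive $d$-polytope has at most $6^{d/2}$ vertices, the number attained by a product of hexagons. This is true for $d\le4$ by the classification. For simplicial reflexive polytopes, Casagrande proved the much stronger bound $3d$ \cite{Casagrande}.

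Our main result shows that this picture is too small by a whole exponential. Throughout the paper, logarithms are to base $2$.

\begin{theorem}\label{count}
For all sufficiently large $d$,
\[
2^{2^{2^{d/(5\log d)}}}\le R(d)\le 2^{2^{2^{d+O(\log d)}}}.
\]
The lower bound remains true if one counts only the reflexive polytopes with one suitably chosen $h^*$-polynomial.
\end{theorem}

The number of $h^*$-polynomials is only doubly exponential, and here the upper and lower bounds agree to first order in the top exponent.

\begin{theorem}\label{hstar}
For $d\ge4$,
\[
2^{2^{d-4}}\le H(d)\le 2^{2^{d+O(\log d)}}.
\]
Moreover, the $h^*$-vectors of reflexive $d$-polytopes contain a non-constant arithmetic progression of length $2^{2^{d-4}}$.
\end{theorem}

Theorem~\ref{count} is possible only because Nill's conjecture fails.

\begin{theorem}\label{vertices}
For every $d\ge45$ there is a reflexive $d$-polytope with more than $6^{d/2}$ vertices. For all sufficiently large $d$, the largest number of vertices of a reflexive $d$-polytope lies between
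\[
2^{2^{d/(5\log d)}}\qquad\text{and}\qquad 2^{2^{d+O(\log d)}}.
\]
\end{theorem}

Geometrically, the class group of a Gorenstein toric Fano variety can have rank doubly exponential in $d^{1-o(1)}$. This behaviour is in fact typical.

\begin{corollary}\label{almostall}
The proportion of reflexive $d$-polytopes which have at least $2^{2^{d/(6\log d)}}$ vertices and at least as many facets tends to $1$ as $d\to\infty$.
\end{corollary}

\begin{example}\label{ex45}
Let $M=2^{5040}-1$. We will see that $1$ is the sum of $1/M^2$ and $43$ further unit fractions. The divisors of $M$ give a lattice polygon with more than $2^{59}$ edges, each at a lattice distance from the origin that divides $M^2$. A $43$-fold pyramid over this polygon is then reflexive of dimension $45$, and $2^{59}>6^{45/2}$. We have not tried to make the dimension as small as possible.
\end{example}

The same method controls the faces of reflexive polytopes. Haase and Melnikov \cite{HM} proved that every lattice polytope $P$ is lattice equivalent to a face of a reflexive polytope. They called the least possible dimension of that polytope the \emph{reflexive dimension} $\refldim(P)$. For a segment of length $\ell$, they obtained a lower bound of order $\log\log\ell$ and an upper bound of order $\sqrt{\log\ell}$. We show that the lower bound is the truth, and find the constant.

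\begin{theorem}\label{dilates}
For every lattice polytope $P$ and every integer $\ell\ge2$,
\[
\refldim(\ell P)\le\refldim(P)+\lceil\log\log\ell\rceil+2.
\]
If $P$ is fixed and has positive dimension, then
\[
\refldim(\ell P)=\log\log\ell+O(\log\log\log\ell)\qquad\text{as }\ell\to\infty.
\]
\end{theorem}

Theorems~\ref{count} and \ref{vertices} leave a factor of order $\log d$ undetermined in the top exponent. We do not remove it unconditionally, but it can be traced to a problem in number theory. For $m\ge1$, let $\mu(m)$ be the least $k\ge0$ for which
\begin{equation}\label{egypt}
\frac1m+\frac1{n_1}+\cdots+\frac1{n_k}=1
\end{equation}
has a solution in positive integers $n_i$, not necessarily distinct. Vose proved that every fraction in $(0,1)$ with denominator $m$ is a sum of $O(\sqrt{\log m})$ unit fractions \cite{Vose}, so $\mu(m)=O(\sqrt{\log m})$. Erd\H{o}s conjectured that $O(\log\log m)$ unit fractions suffice \cite{Erdos}. We recall that a proof was announced by OpenAI in 2026. We have not checked it, so we keep the statement as a hypothesis. It is used only in the second half of the next theorem.

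\begin{theorem}\label{conditional}
Every lattice polygon of area $V\ge4$ has reflexive dimension $O(\log V)$. If $\mu(m)=O(\log\log m)$, then:
\begin{enumerate}
\item every lattice polygon of area $V\ge4$ has reflexive dimension $\Theta(\log\log V)$;
\item the exponent $d/(5\log d)$ in Theorems~\ref{count} and \ref{vertices} may be replaced by $cd$, for some constant $c>0$.
\end{enumerate}
\end{theorem}

\begin{remark}
Several ingredients are borrowed. Haase and Melnikov \cite{HM} already used Egyptian fractions to bound reflexive dimension, and Lemma~\ref{pyramid} is a modest extension of their idea. Reaching $2^K-1$ by few unit fractions, in order to exploit its many prime factors, is Konyagin's idea \cite{Konyagin}; see also \cite{Elsholtz}. Counting polytopes through subfamilies of a polygon with many sides goes back to Arnold \cite{Arnold}. The new steps are the conversion of divisors into facets (Lemma~\ref{parabola}) and the passage to Minkowski summands (Lemma~\ref{summand}).
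\end{remark}

The paper is arranged as follows. Section~\ref{prelim} fixes conventions and derives the upper bounds. Section~\ref{construct} gives two constructions of reflexive polytopes from unit fractions, and Section~\ref{divisors} supplies the unit fractions. In Section~\ref{proofcount} we prove Theorems~\ref{count} and \ref{vertices} and Corollary~\ref{almostall}. In Section~\ref{proofhstar} we prove Theorems~\ref{hstar} and \ref{dilates}, and in Section~\ref{polygons} we prove Theorem~\ref{conditional}.

\section{Preliminaries}\label{prelim}

In this section we set up notation and deduce all our upper bounds from the work of Lagarias and Ziegler.

We allow a lattice polytope to lie in any affine lattice. Two lattice polytopes are \emph{lattice equivalent} if an affine isomorphism of their affine spans identifies both the polytopes and the lattice points. We use three standard facts about reflexive polytopes \cite{Batyrev}. The point $o$ in the definition is the only interior lattice point. A product of reflexive polytopes is reflexive. Polarity is an involution on the equivalence classes, and it exchanges vertices and facets.

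Let $G\subseteq\R^n$ be an $n$-dimensional lattice polytope with the origin in its interior. Write
\begin{equation}\label{facets}
G=\{x\in\R^n\mid\langle a,x\rangle\ge-h_a\text{ for all }a\},
\end{equation}
where $a$ runs over the primitive inner normals of the facets. We call the positive integers $h_a$ the \emph{facet distances} of $G$.

\begin{theorem}[{\cite[Theorems 1 and 2]{LZ}}]\label{LZ}
A lattice polytope in $\R^d$ with exactly one interior lattice point has Euclidean volume at most $14^{d2^{d+1}}$. A $d$-dimensional lattice polytope of Euclidean volume at most $V$ is lattice equivalent to one contained in a lattice cube of side at most $d\cdot d!\,V$.
\end{theorem}

\begin{corollary}\label{upper}
There are integers $B_d=2^{2^{d+O(\log d)}}$ with the following properties.
\begin{enumerate}
\item Every reflexive $d$-polytope is lattice equivalent to one whose lattice points lie in a fixed set of $B_d$ points.
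\item $R(d)\le2^{B_d}$, and at most $(B_d+1)^n$ of the classes have $n$ or fewer vertices.
\item $H(d)\le B_d$.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $V=14^{d2^{d+1}}$ and $B_d=(d\cdot d!\,V+1)^d$. The first statement is Theorem~\ref{LZ}, and the second follows from it. For the third, recall that $h^*_0=1$, and that the $h^*_i$ are non-negative integers \cite{Stanley} whose sum is $d!$ times the Euclidean volume.
\end{proof}

This proves the upper bounds in Theorems~\ref{count}, \ref{hstar} and \ref{vertices}.

\section{Reflexive polytopes from unit fractions}\label{construct}

This section contains our two constructions. Each starts from a simplex given by a sum of unit fractions, and places lattice polytopes over some of its vertices.

\begin{lemma}\label{pyramid}
Suppose that \eqref{egypt} holds, and let $G\subseteq\R^n$ be an $n$-dimensional lattice polytope, with the origin in its interior, whose facet distances divide $m$. Then there is a reflexive polytope of dimension $n+k$ which is a $k$-fold pyramid over a face lattice equivalent to $G$.
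\end{lemma}

\begin{proof}
Give $\R^{k+1}$ coordinates $y_0,\ldots,y_k$ and standard basis $e_0,\ldots,e_k$. Let $\Lambda$ be the set of $(x,y)\in\Z^n\times\Z^{k+1}$ with
\[
\frac{y_0}m+\frac{y_1}{n_1}+\cdots+\frac{y_k}{n_k}=1.
\]
By \eqref{egypt}, $\Lambda$ contains $o=(0;1,\ldots,1)$, so it is an affine lattice of rank $n+k$. Let $Q$ be the convex hull of $G\times\{me_0\}$ and the points $(0,n_ie_i)$ for $1\le i\le k$. Its vertices lie in $\Lambda$. It is a $k$-fold pyramid over $G\times\{me_0\}$, and this face is lattice equivalent to $G$.

The image of $Q$ under $(x,y)\mapsto y$ is the simplex with barycentric coordinates $y_0/m,y_1/n_1,\ldots,y_k/n_k$. The fibre over $y$ is $(y_0/m)G$. With the notation of \eqref{facets}, $Q$ is therefore cut out by
\[
y_i\ge0\quad(0\le i\le k),\qquad\frac m{h_a}\langle a,x\rangle+y_0\ge0\quad\text{for all }a.
\]
Each left hand side is integer-valued on $\Lambda$ and equals $1$ at $o$.
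\end{proof}

At the cost of one more dimension, the divisibility condition need not be imposed on the face itself. It is enough that the face be a Minkowski summand of a polytope which satisfies it.

\begin{lemma}\label{summand}
Suppose that
\[
\frac2m+\frac1{n_1}+\cdots+\frac1{n_k}=1,
\]
and let $G\subseteq\R^n$ be as in Lemma~\ref{pyramid}. If $G=F+F'$ for lattice polytopes $F$ and $F'$, then $F$ is lattice equivalent to a face of a reflexive polytope $Q(F,F')$ of dimension $n+k+1$.
\end{lemma}

\begin{proof}
Give $\R^{k+2}$ coordinates $y_0,y_0',y_1,\ldots,y_k$ and standard basis $e_0,e_0',e_1,\ldots,e_k$. Let $\Lambda$ be the set of $(x,y)\in\Z^n\times\Z^{k+2}$ with
\begin{equation}\label{lattice}
\frac{y_0+y_0'}m+\frac{y_1}{n_1}+\cdots+\frac{y_k}{n_k}=1,\qquad y_0\equiv y_0'\pmod m.
\end{equation}
This is an affine lattice of rank $n+k+1$ containing $o=(0;1,\ldots,1)$. Define
\[
Q(F,F')=\conv\bigl(F\times\{me_0\},\ F'\times\{me_0'\},\ (0,n_1e_1),\ldots,(0,n_ke_k)\bigr).
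\]
Its vertices satisfy both conditions in \eqref{lattice}, and its face $F\times\{me_0\}$ is lattice equivalent to $F$. The image under $(x,y)\mapsto y$ is the simplex on which all coordinates are non-negative. The fibre over $y$ is $(y_0F+y_0'F')/m$. In particular, the polytope has dimension $n+k+1$.

For a facet normal $a$ of $G$, let $-g_a$ and $-g_a'$ be the minima of $\langle a,\cdot\rangle$ on $F$ and $F'$. These are integers, and $g_a+g_a'=h_a$. The normal fan of $G$ refines the normal fan of every fibre. Hence $Q(F,F')$ is cut out by the non-negativity of the coordinates of $y$ and of the functions
\[
u_a=\frac m{h_a}\langle a,x\rangle+\frac{g_ay_0+g_a'y_0'}{h_a}
=\frac m{h_a}\langle a,x\rangle+y_0+g_a'\,\frac{y_0'-y_0}{h_a}.
\]
On $\Lambda$ we have $h_a\mid m\mid y_0'-y_0$, so $u_a$ is integer-valued. Finally, $u_a$ and all the coordinates of $y$ equal $1$ at $o$.
\end{proof}

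\section{Denominators with many divisors}\label{divisors}

Our aim here is to find an odd integer $M$ with very many divisors for which $\mu(M^2)$ is small. The argument is a version of Konyagin's \cite{Konyagin}, made shorter by the fact that we allow repeated denominators. We write $\tau(M)$ for the number of positive divisors of $M$.

Note first that if $m\ge2$, then \eqref{egypt} has a solution for every $k\ge\mu(m)$, since $1/n=1/(2n)+1/(2n)$.

\begin{lemma}\label{steps}
For every $m\ge1$ we have $\mu(2m)\le\mu(m)+1$, and each of
\[
\mu(2m+1),\qquad\mu(m(m+2)),\qquad\mu((m+1)^2)
\]
is at most $\mu(m)+2$.
\end{lemma}

\begin{proof}
In \eqref{egypt}, replace $1/m$ by one of the following expressions, each of which equals $1/m$:
\begin{gather*}
\frac1{2m}+\frac1{2m},\qquad
\frac1{2m+1}+\frac1{2m}+\frac1{2m(2m+1)},\\
\frac1{m(m+2)}+\frac1{m(m+2)}+\frac1{m+2},\qquad
\frac1{(m+1)^2}+\frac1{m+1}+\frac1{m(m+1)^2}.\qedhere
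\end{gather*}
\end{proof}

\begin{lemma}\label{mersenne}
Let $K\ge2$ and $M=2^K-1$. Suppose that the binary expansion of $K-1$ has $b$ digits, of which $s$ equal $1$. Then
\[
\mu(M^2)\le2(b+s)-1\le4\log K+3,\qquad\tau(M)\ge2^{\tau(K)-2}.
\]
\end{lemma}

\begin{proof}
If $m=2^j-1$, then $2m+1=2^{j+1}-1$ and $m(m+2)=2^{2j}-1$. By Lemma~\ref{steps}, increasing $j$ by one or doubling it increases $\mu(2^j-1)$ by at most $2$. We have $\mu(2^1-1)=0$, and $K-1$ is reached from $1$ by $b-1$ doublings and $s-1$ increments. Hence
\[
\mu(2^{K-1}-1)\le2(b+s)-4.
\]
Since $M-1=2(2^{K-1}-1)$, Lemma~\ref{steps} gives
\[
\mu(M^2)\le\mu(M-1)+2\le2(b+s)-1.
\]
The next inequality follows from $s\le b\le\log K+1$.

By the theorem of Bang and Zsigmondy \cite{Zsigmondy}, for every positive integer $j\ne1,6$ there is a prime modulo which $2$ has order exactly $j$. If $j\mid K$, this prime divides $M$. So $M$ has at least $\tau(K)-2$ distinct prime factors.
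\end{proof}

\begin{corollary}\label{goodM}
For all sufficiently large $d$, there is an odd integer $M\ge3$ with
\[
\mu(M^2)\le d-2,\qquad\tau(M)\ge2\cdot2^{2^{d/(5\log d)}}.
\]
\end{corollary}

\begin{proof}
Let $K$ be the product of the first $r=\lfloor2d/(9\log d)\rfloor$ primes, and let $M=2^K-1$. By the prime number theorem,
\[
\log K=(1+o(1))\,r\log r\le(2/9+o(1))\,d.
\]
Thus $4\log K+3\le d-2$ for large $d$. Also $\tau(M)\ge2^{2^r-2}$, and $2/9>1/5$.
\end{proof}

\section{Proof of Theorems~\ref{count} and \ref{vertices}}\label{proofcount}

We now turn the divisors of $M$ into the edges of a polygon to which Lemma~\ref{pyramid} applies.

Fix an odd integer $M\ge3$. Let $D$ be the set of its positive and negative divisors, so that $|D|=2\tau(M)$. For a set $T$ with $\{-M,M\}\subseteq T\subseteq D$, define
\[
G_T=\{(x_1,x_2)\in\R^2\mid x_2\le M^2,\ \ x_2\ge2tx_1-t^2\text{ for all }t\in T\}.
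\]

\begin{lemma}\label{parabola}
The set $G_T$ is a lattice polygon with $|T|+1$ edges and with the origin in its interior. Its facet distances divide $M^2$, and its vertices belong to
\[
W=\Bigl\{\Bigl(\frac{t+t'}2,\ tt'\Bigr)\Bigm|t,t'\in D\Bigr\}.
\]
Different sets $T$ give different polygons.
\end{lemma}

\begin{proof}
The line $x_2=2tx_1-t^2$ is tangent to the parabola $x_2=x_1^2$ at $(t,t^2)$, and the tangents at $t$ and $t'$ meet at $((t+t')/2,tt')$. Let $t_1<\cdots<t_r$ be the elements of $T$. Then $G_T$ has one edge on each of these tangents and one on the line $x_2=M^2$. Its vertices are $(\pm M,M^2)$ and the points
\[
\bigl((t_i+t_{i+1})/2,\ t_it_{i+1}\bigr),\qquad1\le i<r.
\]
They lie in $W$, and $W\subseteq\Z^2$ because every element of $D$ is odd.

The primitive inner normals are $(-2t,1)$ for $t\in T$, and $(0,-1)$. The corresponding facet distances are $t^2$ and $M^2$, which are positive and divide $M^2$. The set $T$ is recovered from the slopes of the edges.
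\end{proof}

Suppose that $d-2\ge\mu(M^2)$, and fix a solution of \eqref{egypt} with $m=M^2$ and $k=d-2$. Lemma~\ref{pyramid} gives a reflexive $d$-polytope $Q_T$ which is a $(d-2)$-fold pyramid over $G_T$. It has $|T|+d-1$ vertices.

\begin{example}
Take $M=3$ and $1=\frac19+\frac12+\frac13+\frac1{18}$. The polygon $G_D$ has vertices $(0,-1)$, $(\pm2,3)$ and $(\pm3,9)$, and facet distances $1$ and $9$. The polytope $Q_D$ is reflexive of dimension $5$ and has $8$ vertices.
\end{example}

\begin{proof}[Proof of Theorem~\ref{vertices}]
The polytope $Q_D$ has more than $2\tau(M)$ vertices. Together with Corollaries~\ref{goodM} and \ref{upper}, this proves the second statement.

For the first, take $K=5040$ and $M=2^K-1$. We have $\tau(K)=60$, and $K-1=5039$ has binary expansion $1001110101111$, so $b=13$ and $s=9$. Lemma~\ref{mersenne} gives $\mu(M^2)\le43$ and $\tau(M)\ge2^{58}$. We obtain a reflexive polytope $Q_D$ of dimension $45$ with more than $2^{59}$ vertices. The product $Q_D\times[-1,1]$ has dimension $46$ and more than $2^{60}$ vertices.

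Now $6^{23}<8\cdot10^{17}<2^{60}$, and hence also $6^{45/2}<2^{59}$. This settles $d=45$ and $d=46$. Taking the product with a reflexive hexagon raises the dimension by $2$ and multiplies the number of vertices by $6$, which gives all $d\ge45$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{count}]
Choose $M$ as in Corollary~\ref{goodM}, and write $\tau=\tau(M)$. There are $4^{\tau-1}-1$ sets $T$ as above with $|T|\ge3$. For each of them, $G_T$ is the only $2$-dimensional face of $Q_T$ which is not a triangle. Consequently, a lattice equivalence from $Q_T$ to $Q_{T'}$ induces an affine isomorphism from $G_T$ to $G_{T'}$.

Fix $T$ and three vertices of $G_T$. Such an isomorphism, and with it the set $T'$, is determined by the images of these three vertices. The images lie in $W$, and $|W|\le(2\tau)^2$. So each equivalence class arises from at most $(2\tau)^6$ of the sets, and for large $d$
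\[
R(d)\ge\frac{4^{\tau-1}-1}{(2\tau)^6}\ge2^\tau.
\]

By Corollary~\ref{upper}, $\log H(d)\le2^{d+O(\log d)}$, which is less than $\tau/2$ for large $d$. Hence at least $2^{\tau/2}$ of the classes share one $h^*$-polynomial. Since $\tau/2\ge2^{2^{d/(5\log d)}}$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{almostall}]
Let $n=2^{2^{d/(6\log d)}}$. By Corollary~\ref{upper}, the logarithm of the number of classes with at most $n$ vertices is at most $n\,2^{d+O(\log d)}$. By Theorem~\ref{count}, this is $o(\log R(d))$. Polarity gives the same bound for the classes with at most $n$ facets.
\end{proof}

\section{$h^*$-polynomials and reflexive dimension}\label{proofhstar}

In this section we apply Lemma~\ref{summand} to prove Theorems~\ref{hstar} and \ref{dilates}. Here $m$ need not have many divisors. It only has to be large.

Define $\sigma_0=1$ and $\sigma_{j+1}=\sigma_j(\sigma_j+1)$, so that the numbers $\sigma_j+1$ form Sylvester's sequence. Then $\sigma_k\ge2^{2^{k-1}}$ for $k\ge1$. From $1/\sigma_j=1/(\sigma_j+1)+1/\sigma_{j+1}$ we obtain
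\begin{equation}\label{sylvester}
\frac2m+\sum_{j=0}^{k-1}\frac1{\sigma_j+1}=1,\qquad\text{where }m=2\sigma_k.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{hstar}]
The upper bound is Corollary~\ref{upper}. For the lower bound, use \eqref{sylvester} with $k=d-3$, and let $G=[-m,m]^2$. For each integer $0\le\ell\le2m$ we have $G=F_\ell+F'_\ell$, where
\[
F_\ell=[0,\ell]\times[-m,m],\qquad F_\ell'=[-m,m-\ell]\times\{0\}.
\]
By Lemma~\ref{summand}, $Q_\ell=Q(F_\ell,F'_\ell)$ is reflexive of dimension $d$.

Let $Y_t$ be the set of non-negative integer vectors $y$ which satisfy \eqref{lattice} with the right hand side $1$ replaced by $t$. This set does not depend on $\ell$. The lattice points of $tQ_\ell$ are the pairs $(x,y)$ with $y\in Y_t$ and $x$ an integer point of
\[
\frac{y_0F_\ell+y_0'F_\ell'}m=\Bigl[-y_0',\ y_0'+\ell\,\frac{y_0-y_0'}m\Bigr]\times[-y_0,y_0].
\]
This rectangle has integer vertices, so
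\[
f_{Q_\ell}(t)=\sum_{y\in Y_t}(2y_0+1)\Bigl(2y_0'+1+\ell\,\frac{y_0-y_0'}m\Bigr).
\]
Thus the Ehrhart polynomial of $Q_\ell$, and hence its $h^*$-vector, is an affine function of $\ell$.

The only elements of $Y_1$ with $y_0\ne y_0'$ are $me_0$ and $me_0'$. Therefore the coefficient of $\ell$ in $f_{Q_\ell}(1)$ is $(2m+1)-1=2m\ne0$. We obtain a non-constant progression of length $2m+1>2^{2^{d-4}}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{dilates}]
Realize $P$ as a face of a reflexive polytope $S$ of dimension $\refldim(P)$, whose interior lattice point is the origin. Use \eqref{sylvester} with $k=\lceil\log\log\ell\rceil+1$, so that $m\ge\ell$. All facet distances of $mS$ equal $m$, and
\[
mS=\ell S+(m-\ell)S.
\]
By Lemma~\ref{summand}, $\ell S$ is lattice equivalent to a face of a reflexive polytope of dimension $\refldim(P)+k+1$. Since $\ell P$ is a face of $\ell S$, the first statement follows.

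If $P$ has positive dimension, then $\ell P$ contains more than $\ell$ lattice points. Writing $d=\refldim(\ell P)$, Corollary~\ref{upper} gives $\log\log\ell\le d+O(\log d)$. Combined with the first statement, this proves the second.
\end{proof}

\section{Arbitrary polygons}\label{polygons}

It remains to prove Theorem~\ref{conditional}. We show that every lattice polygon is a summand of one whose facet distances divide a fairly small integer. For $n\ge1$, let
\[
E_n=2^{n^2+n}\prod_{j=1}^n(2^j+1),
\]
and note that $\log E_n=O(n^2)$.

\begin{lemma}\label{dense}
For every real number $\xi$ with $2^{n^2}\le\xi\le2^{n^2+n}$, there is a divisor $h$ of $E_n$ with $0\le\xi-h\le2^{-n}\xi$.
\end{lemma}

\begin{proof}
Write $\xi=2^e\rho_0$, with $e$ an integer and $1\le\rho_0<2$. For $j=1,\ldots,n$, put $\rho_j=\rho_{j-1}/(1+2^{-j})$ if this quotient is at least $1$, and $\rho_j=\rho_{j-1}$ otherwise. Since $(1+2^{-j})^2>1+2^{1-j}$, induction gives $1\le\rho_j<1+2^{-j}$.

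Let $J$ be the set of steps at which we divided, and set
\[
h=\xi/\rho_n=2^e\prod_{j\in J}(1+2^{-j}).
\]
We have $\sum_{j\in J}j\le n^2\le e\le n^2+n$, so $h$ is an integer dividing $E_n$. The bounds on $\rho_n$ give the required inequalities.
\end{proof}

\begin{lemma}\label{polygon}
Let $F\subseteq[0,L]^2$ be a lattice polygon, where $L\ge2$, and suppose that $2^n\ge18L^5$. Then $\refldim(F)\le\mu(E_n)+3$.
\end{lemma}

\begin{proof}
Let $A$ be the set of primitive vectors in $[-L,L]^2$, in cyclic order. Consecutive elements form a basis of $\Z^2$. So the neighbours $a^-$ and $a^+$ of $a\in A$ satisfy $a^-+a^+=b_aa$, for an integer $b_a$ with $|b_a|\le2L$. For $h\in\Z^A$, put
\[
\lambda_a(h)=h_{a^-}+h_{a^+}-b_ah_a.
\]
We use the standard description of polygons whose normal fan is refined by this smooth fan \cite[Sections 2.5 and 3.4]{Fulton}. If all $\lambda_a(h)\ge0$, then the inequalities $\langle a,x\rangle\ge-h_a$ define a lattice polytope, whose face with inner normal $a$ has lattice length $\lambda_a(h)$. Addition of such vectors $h$ corresponds to Minkowski addition. The polygon $F$ arises in this way from some $g\in\Z^A$ with $0\le\lambda_a(g)\le L$.

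Set $z_a=\sum_{a'\in A}|\det(a,a')|$, so that $1\le z_a\le18L^4$. The vector $z$ defines a zonotope all of whose edges have lattice length $4$, that is, $\lambda_a(z)=4$ for all $a$. Let $X=2^{n^2}$. By Lemma~\ref{dense}, there are divisors $h_a$ of $E_n$ with
\[
0\le Xz_a-h_a\le2^{-n}Xz_a\le X/L.
\]
It follows that
\[
\lambda_a(h)\ge4X-(2+2L)X/L\ge X\ge L\ge\lambda_a(g).
\]
Therefore $h$ defines a lattice polygon $G$ whose facet distances divide $E_n$, and $h-g$ defines a lattice polytope $F'$ with $G=F+F'$. Now apply Lemma~\ref{summand} with $m=2E_n$ and $k=\mu(E_n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{conditional}]
Let $F$ be a lattice polygon of area $V\ge4$. By Theorem~\ref{LZ}, we may assume that $F\subseteq[0,L]^2$ with $L=4V$. Lemma~\ref{polygon} applies with $n=O(\log V)$, and Vose's bound gives $\mu(E_n)=O(n)$. This proves the unconditional statement.

Now assume that $\mu(m)=O(\log\log m)$. Then $\mu(E_n)=O(\log n)=O(\log\log V)$. By Pick's formula, $F$ contains more than $V$ lattice points, so Corollary~\ref{upper} gives the matching lower bound. This proves (1).

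For (2), let $M$ be the product of the first $r$ odd primes. Then $\tau(M)=2^r$ and $\mu(M^2)=O(\log r)$. For a small enough constant $c'>0$ and large $d$, we may take $r=\lfloor2^{c'd}\rfloor$ and still have $\mu(M^2)\le d-2$. Using this $M$ in place of Corollary~\ref{goodM}, the proofs in Section~\ref{proofcount} give (2) for any $c<c'$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Arnold}
V.~I. Arnold, \emph{Statistics of integral convex polygons}, Funct. Anal. Appl. \textbf{14} (1980), 79--81.

\bibitem{Batyrev}
V.~Batyrev, \emph{Dual polyhedra and mirror symmetry for Calabi--Yau hypersurfaces in toric varieties}, J. Algebraic Geom. \textbf{3} (1994), 493--535.

\bibitem{Casagrande}
C.~Casagrande, \emph{The number of vertices of a Fano polytope}, Ann. Inst. Fourier \textbf{56} (2006), 121--130.

\bibitem{Elsholtz}
C.~Elsholtz, \emph{Egyptian fractions with odd denominators}, Q. J. Math. \textbf{67} (2016), 425--430.

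\bibitem{Erdos}
P.~Erd\H{o}s, \emph{On a Diophantine equation} (Hungarian), Mat. Lapok \textbf{1} (1950), 192--210.

\bibitem{Fulton}
W.~Fulton, \emph{Introduction to toric varieties}, Annals of Mathematics Studies, vol. 131, Princeton University Press, 1993.

\bibitem{HM}
C.~Haase and I.~Melnikov, \emph{The reflexive dimension of a lattice polytope}, Ann. Comb. \textbf{10} (2006), 211--217.

\bibitem{Hibi}
T.~Hibi, \emph{Dual polytopes of rational convex polytopes}, Combinatorica \textbf{12} (1992), 237--240.

\bibitem{Konyagin}
S.~V. Konyagin, \emph{Double exponential lower bound for the number of representations of unity by Egyptian fractions}, Math. Notes \textbf{95} (2014), 277--281.

\bibitem{KS3}
M.~Kreuzer and H.~Skarke, \emph{Classification of reflexive polyhedra in three dimensions}, Adv. Theor. Math. Phys. \textbf{2} (1998), 853--871.

\bibitem{KS4}
M.~Kreuzer and H.~Skarke, \emph{Complete classification of reflexive polyhedra in four dimensions}, Adv. Theor. Math. Phys. \textbf{4} (2000), 1209--1230.

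\bibitem{LZ}
J.~Lagarias and G.~Ziegler, \emph{Bounds for lattice polytopes containing a fixed number of interior points in a sublattice}, Canad. J. Math. \textbf{43} (1991), 1022--1035.

\bibitem{NillGorenstein}
B.~Nill, \emph{Gorenstein toric Fano varieties}, Manuscripta Math. \textbf{116} (2005), 183--210.

\bibitem{NillSimplices}
B.~Nill, \emph{Volume and lattice points of reflexive simplices}, Discrete Comput. Geom. \textbf{37} (2007), 301--320.

\bibitem{Skarke}
H.~Skarke, \emph{How to classify reflexive Gorenstein cones}, in Strings, gauge fields, and the geometry behind, World Scientific, 2013.

\bibitem{Stanley}
R.~Stanley, \emph{Decompositions of rational convex polytopes}, Ann. Discrete Math. \textbf{6} (1980), 333--342.

\bibitem{StaAdditive}
A.~Stapledon, \emph{Additive number theory and inequalities in Ehrhart theory}, Int. Math. Res. Not. IMRN (2016), 1497--1540; arXiv:0904.3035.

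\bibitem{Vose}
M.~Vose, \emph{Egyptian fractions}, Bull. London Math. Soc. \textbf{17} (1985), 21--24.

\bibitem{Zsigmondy}
K.~Zsigmondy, \emph{Zur Theorie der Potenzreste}, Monatsh. Math. Phys. \textbf{3} (1892), 265--284.

\end{thebibliography}

\end{document}
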